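\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\liea}[1]{\mathfrak{#1}}
\newcommand{\lieg}[1]{\mathrm{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{recipe}[thm]{Recipe}

\begin{document}

\title[Multiplicities of admissible characters]
{Multiplicities of admissible characters and wave front cycles
for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
A nilpotent element $f$ of a classical Lie algebra over a $p$-adic
field defines a generalized Whittaker quotient $\pi_f$ of every
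representation $\pi$ of the group. For even $f$ it is the quotient by an
admissible character in the sense of Lynch. We show that if $\pi$ is
tempered and the Jordan blocks of $f$ have good parity, then $\dim\pi_f$
is a number of Gelfand--Tsetlin patterns. These are chains of tempered
representations of smaller classical groups, one for each Jordan block,
linked by Gan--Gross--Prasad multiplicities. Hence the dimension is
determined by root numbers. We obtain the leading orbits and the leading
coefficients in the character expansion of every representation with a
generic parameter, in all residual characteristics. In particular, the
wave front set conjecture of Jiang, Liu and Zhang holds over $p$-adic
fields.

\section*{Introduction}

Let $\liea{g}=\bigoplus_j\liea{g}_j$ be a graded reductive Lie algebra
and let $\liea{n}=\bigoplus_{j>0}\liea{g}_j$. An element $f$ of degree
$-1$ defines a character of $\liea{n}$. Lynch~\cite{l} calls this
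character admissible if $f$ commutes with no nonzero element of
$\liea{n}$. Baur and Wallach~\cite{bw} classified the parabolic
subalgebras that carry such a character, and Baur~\cite{b} gave normal
forms for the characters in the classical case. They are of interest
because each of them leads to a generalized Whittaker model. The
question behind the subject is therefore the following. Given an
irreducible representation and an admissible character, how many
equivariant functionals are there?

Over a $p$-adic field this is also a question about characters. Every
nilpotent element $f$ defines a quotient $\pi_f$ of a representation
$\pi$. M{\oe}glin and Waldspurger~\cite{mw} proved that the maximal
orbits with $\pi_f\neq0$ are the leading orbits in the expansion of the
character of $\pi$ at the identity, and that the numbers $\dim\pi_f$ are
the leading coefficients. These data form the wave front cycle of $\pi$.

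The theorem identifies two invariants but computes neither. Answers are
known for $\lieg{GL}_n$~\cite{mw}. For large $p$ there is a reduction to
finite groups in depth zero~\cite{bm}, and the leading orbits are known
for the tempered representations of unipotent reduction of odd
orthogonal groups~\cite{w20}. Tsai~\cite{t} showed that the leading
orbits need not be conjugate over the algebraic closure, so the general
answer cannot be a single partition. Jiang, Liu and Zhang~\cite{jlz}
attached a set of rational nilpotent orbits to a generic enhanced
Langlands parameter of a classical group. They conjectured that its
maximal members are the leading orbits. In~\cite{jllmz} it is shown that
all orbits of this set have $\pi_f\ne0$, and the real groups are
treated. Over $p$-adic fields it remained to show that every leading
orbit belongs to the set.

In this paper we prove the conjecture over $p$-adic fields, and we
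compute the multiplicities as well. We write $f$ as an orthogonal sum of
Jordan blocks and remove the blocks one at a time, the longest first.
Each removal turns a representation into a representation of a smaller
classical group. The latter is in general of infinite length, and the
difficulty is to see that its Whittaker quotients are accounted for by
its irreducible quotients. The main idea is that these representations
carry a natural inner product. It is given by an integral over a compact
set which does not depend on the representation. It therefore commutes
with direct integrals and preserves temperedness.

Section one contains the recipes and the statements. The known results
we rely on are collected in section two. The inner product is
constructed in section three, where the main theorems are proved. In
section four we make the patterns explicit for orthogonal groups, and
deduce an upper bound for the wave front set of a supercuspidal
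representation.

\section{Results}\label{section:results}

Let $F$ be a finite extension of $\mathbb{Q}_p$ with uniformizer
$\varpi$, and let $\psi$ be a nontrivial character of $F$. Let $V$ be a
quadratic space over $F$, a symplectic space over $F$, or a hermitian
space over a quadratic extension of $F$. Accordingly $G$ is
$\lieg{SO}(V)$, one of $\lieg{Sp}(V)$ and $\lieg{Mp}(V)$, or
$\lieg{U}(V)$, and $\liea{g}$ is its Lie algebra. Representations are
smooth, and those of $\lieg{Mp}(V)$ are genuine. Unipotent subgroups are
lifted to $\lieg{Mp}(V)$ in the canonical way. All dimensions and
cardinalities are taken in $\{0,1,2,\dots,\infty\}$, with
$0\cdot\infty=0$.

Let $(e,h,f)$ be an $\liea{sl}_2$-triple in $\liea{g}$, possibly zero.
From now on $\liea{g}_i$ is the $i$-eigenspace of $\ad h$. We put
\[
\chi(X)=\operatorname{tr}_F(fX),\qquad \psi_f(\exp X)=\psi(\chi(X)),
\qquad U=\exp\liea{g}_{\ge1},\qquad N=\exp\liea{g}_{\ge2}.
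\]
The functional $\chi$ vanishes on $\liea{g}_i$ for $i\ne2$, and
$\chi([X,Y])$ is a symplectic form on $\liea{g}_1$. Let $\omega_f$ be
the irreducible representation of $U$ on which $N$ acts by $\psi_f$. The
generalized Whittaker quotient of a representation $\pi$ is the space of
coinvariants
\[
\pi_f=(\pi\otimes\overline{\omega}_f)_U .
\]

We call $f$ and its orbit \emph{good} if all Jordan blocks of $f$ are
odd in the orthogonal case, and even in the symplectic case. In the
unitary case every $f$ is good. A good element of an orthogonal or
symplectic Lie algebra has $\liea{g}_1=0$. After halving the grading,
$\omega_f=\psi_f$ is then an admissible character in the sense of Lynch.

\begin{recipe}\label{recipe:blocks}
Let $f$ be good, with Jordan blocks $n_1\ge\dots\ge n_r$. The
multiplicity spaces of the $\liea{sl}_2$-module $V$ carry quadratic or
hermitian forms, up to a scalar. Diagonalizing these forms, we write
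\[
V=V_1\perp\dots\perp V_r,
\]
where $V_i$ is an irreducible $\liea{sl}_2$-module of dimension $n_i$.
Put $V^{(i)}=V_{i+1}\perp\dots\perp V_r$. Let $G_0=G$, and let $G_i$ be
the group of the same kind attached to $V^{(i)}$. In the symplectic case
we take $G_i$ metaplectic exactly if $G_{i-1}$ is not. Let $f_i$ be the
element of the Lie algebra of $G_{i-1}$ that equals $f$ on $V_i$ and
zero on $V^{(i)}$.
\end{recipe}

\begin{recipe}\label{recipe:step}
Let $\sigma$ be a representation of $G_{i-1}$. We make $\sigma_{f_i}$
into a representation of $G_i$ through the diagonal action.

If $n_i$ is odd, $\omega_{f_i}$ is a character and $G_i$ acts trivially
on it. In particular $\sigma_{f_i}$ is the restriction of $\sigma$ if
$n_i=1$.

If $n_i$ is even, the degree one space for $f_i$ is isomorphic to
$V^{(i)}$, and we use the Weil representation on $\omega_{f_i}$. In the
unitary case we fix a splitting character for this purpose.

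For irreducible representations $\sigma$ of $G_{i-1}$ and $\sigma'$ of
$G_i$ we put
\[
m_i(\sigma,\sigma')=\dim\Hom_{G_i}(\sigma_{f_i},\sigma').
\]
\end{recipe}

These are the Bessel ($n_i$ odd) and Fourier--Jacobi ($n_i$ even)
multiplicities of Gan, Gross and Prasad~\cite{ggp}. They are $0$ or $1$.
For tempered representations they are given by root numbers, see
Section~\ref{section:background}.

\begin{defn}
Let $\pi$ be an irreducible representation of $G$. A \emph{pattern} for
$(\pi,f)$ is a sequence $(\sigma_0,\sigma_1,\dots,\sigma_r)$ of classes
of irreducible representations of $G_0,\dots,G_r$ such that
$\sigma_0=\pi$ and $m_i(\sigma_{i-1},\sigma_i)\neq0$ for all $i$. It is
called unitary, resp.\ tempered, if $\sigma_1,\dots,\sigma_r$ are.
\end{defn}

\begin{thm}\label{thm:count}
Let $\pi$ be an irreducible representation of $G$ and let $f$ be good.

(1) The number of all patterns for $(\pi,f)$ is at most $\dim\pi_f$.

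(2) If $\pi$ is unitary, $\dim\pi_f$ is the number of unitary patterns.

(3) If $\pi$ is tempered, $\dim\pi_f$ is the number of tempered
patterns.
\end{thm}

For compact $G$ we have $f=0$, and the theorem is the usual count of a
Gelfand--Tsetlin basis.

Near the identity the character of $\pi$ has the Harish-Chandra--Howe
expansion $\sum_{\mathcal O}c_{\mathcal O}(\pi)\hat\mu_{\mathcal O}$, a
sum over the nilpotent orbits in $\liea{g}$. We order the orbits by
closure in the $p$-adic topology. The \emph{leading orbits} are the
maximal ones with $c_{\mathcal O}(\pi)\ne0$. Measures and the Fourier
transform are normalized so that Theorem~\ref{thm:mw} below holds. A
Langlands parameter is called generic if its adjoint $L$-function has no
pole at $s=1$. Tempered parameters are generic.

\begin{thm}\label{thm:cycle}
Let $\pi$ be an irreducible representation of $G$ that is tempered or,
more generally, has a generic parameter. The leading orbits of $\pi$ are
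the maximal elements of the set of good orbits that have a tempered
pattern. If $\mathcal O$ is a leading orbit and $f\in\mathcal O$, then
\[
c_{\mathcal O}(\pi)=\#\{\text{tempered patterns for }(\pi,f)\}.
\]
\end{thm}

Let $\operatorname{WF}_{\mathrm{ari}}(\pi)$ be the set of good orbits
that have a pattern all of whose members have generic parameters. By
Theorem~\ref{thm:ggp}, such a pattern is a sequence of successive
descents of the enhanced parameter of $\pi$. So this is the arithmetic
wave front set of~\cite{jlz}. The next statement is the $p$-adic case of
the Wavefront Set Conjecture of~\cite{jlz}, see also
\cite[Conjecture~1.1]{jllmz}.

\begin{cor}\label{cor:jlz}
If $\pi$ has a generic parameter, the following sets coincide: the
maximal elements of $\operatorname{WF}_{\mathrm{ari}}(\pi)$, the maximal
orbits with $\pi_f\neq0$, and the leading orbits of $\pi$.
\end{cor}

\begin{re}
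Theorem~\ref{thm:count} and the tempered case of
Theorem~\ref{thm:cycle} do not use the local Langlands correspondence.
It enters only through Theorem~\ref{thm:ggp}, when patterns are
translated into root numbers. We make no claim about real groups or
about the coefficients of non-leading orbits.

Deng~\cite{d} has recently shown, for linear groups, that $\pi_f\ne0$
exactly if $f$ lies in the closure of a leading orbit. Together with
Theorem~\ref{thm:cycle} this decides whether $\pi_f$ vanishes for every
nilpotent $f$, good or not. We do not use his result.
\end{re}

\section{Background on Whittaker quotients}\label{section:background}

The first result is due to M{\oe}glin and Waldspurger~\cite{mw}. It was
extended to $p=2$ by Varma~\cite{v} and to covering groups by
Patel~\cite{p}.

\begin{thm}\label{thm:mw}
Let $\pi$ be irreducible. Its leading orbits are the maximal orbits
with $\pi_f\neq0$. For $f$ in a leading orbit $\mathcal O$ we have
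$\dim\pi_f=c_{\mathcal O}(\pi)<\infty$.
\end{thm}

The multiplicity one theorem is proved in \cite{agrs,w12a,s} and
\cite[\S\S15--16]{ggp}.

\begin{thm}\label{thm:one}
For all irreducible $\sigma$ and $\sigma'$ we have
$m_i(\sigma,\sigma')\le1$.
\end{thm}

The local Langlands correspondence attaches to an irreducible
representation a parameter $\phi$ and a character $\eta$ of the
component group of $\phi$. For even orthogonal groups it does so up to
conjugation by the full orthogonal group, which does not affect $m_i$.
The following is the local Gan--Gross--Prasad conjecture
\cite[\S17]{ggp}. It was proved, using the correspondence, in
\cite{w12b,mw12} for orthogonal groups, in \cite{bp,gi} for unitary
groups, and in~\cite{a} for symplectic and metaplectic groups.

\begin{thm}\label{thm:ggp}
(1) A representation with a generic parameter is an irreducible standard
module. That is, it is parabolically induced from
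$\tau_1|\det|^{s_1}\otimes\dots\otimes\tau_k|\det|^{s_k}\otimes\pi^0$,
where the $\tau_j$ and $\pi^0$ are tempered and the $s_j$ are positive.

(2) Let $\sigma$ and $\sigma'$ have generic enhanced parameters
$(\phi,\eta)$ and $(\phi',\eta')$. Then $m_i(\sigma,\sigma')=1$ if and
only if $(\eta,\eta')$ is the distinguished pair of characters attached
to $(\phi,\phi')$ in~\cite{ggp}. Its values are products of root
numbers of tensor products of summands of $\phi$ and $\phi'$, and of
values of determinants at $-1$.
\end{thm}

The formula for orthogonal groups is recalled in
Section~\ref{section:orthogonal}.

Next we state the Stone--von Neumann theorem in the form we need, cf.\
\cite[\S2]{ggs2}. If $M$ is a unipotent subgroup with
$\chi([\liea{m},\liea{m}])=0$, we write $\pi_{M,f}$ for the largest
quotient of $\pi$ on which $M$ acts by $\psi_f$.

\begin{lemma}\label{lemma:svn}
Let $R$ be a unipotent subgroup of $G$. Let
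$\liea{z}\supset[\liea{r},\liea{r}]$ be a subspace of $\liea{r}$ such
that $\chi([\liea{r},\liea{z}])=0$ and $\chi([X,Y])$ is nondegenerate
on $\liea{r}/\liea{z}$. Let $\liea{m}/\liea{z}$ be a Lagrangian
subspace. Then $\omega=\operatorname{ind}_M^R\psi_f$ is irreducible and
independent of $\liea{m}$. It has, up to a scalar, exactly one
$(M,\psi_f)$-equivariant functional, and this functional gives an
isomorphism $\pi_{M,f}\cong(\pi\otimes\overline\omega)_R$.
\end{lemma}

In particular $\pi_f\cong\pi_{M,f}$ if $\liea{m}$ is the sum of
$\liea{g}_{\ge2}$ and a Lagrangian subspace of $\liea{g}_1$.

Finally we recall some facts on unitary representations, see
\cite{dix}, \cite[Appendices F and G]{bhv} and~\cite{chh}. We call a
representation with an invariant inner product tempered if its
completion is weakly contained in the regular representation. For
irreducible representations this is the usual notion. It suffices to
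check that, for $v$ in a spanning set, $\langle gv,v\rangle$ is a
locally uniform limit of compactly supported functions of positive type.
A separable unitary representation is a direct integral of irreducible
ones, and almost all of these are weakly contained in it. For our
groups the smooth vectors of an irreducible unitary representation form
an irreducible admissible representation. A group with a nonzero
finite-dimensional tempered representation is amenable.

\section{Construction, Proofs}

Up to Proposition~\ref{prop:spectral} the triple $(e,h,f)$ is
arbitrary. Choose a small lattice $L=\bigoplus L_i$ in $\liea{g}$, with
$L_i\subset\liea{g}_i$ and $[L,L]\subset p^2L$. For $k\geq1$ the
Campbell--Hausdorff formula shows that $\exp(\varpi^kL)$ is a group and
that
\begin{equation}\label{eq:ch}
\log(\exp X\exp Y)\in X+Y+\varpi^{2k}L\qquad(X,Y\in\varpi^kL).
\end{equation}
By successive approximation,
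$\exp(\varpi^kL)=\exp(\varpi^kL_{\ge2})\exp(\varpi^kL_{\le1})$. In
$\lieg{Mp}(V)$ we define $\exp X$ as the square of a lift of
$\exp(X/2)$. This commutes with conjugation. It agrees with the
splittings over unipotent subgroups and over $\exp(\varpi^kL)$ for large
$k$.

Let $t\in G$ lie over $\varpi^h$, so that $\Ad t=\varpi^i$ on
$\liea{g}_i$. The compact groups
\[
U_j=t^{-j}\exp(L_{\ge1})\,t^j,\qquad N_j=U_j\cap N
\]
increase with $j$ and exhaust $U$ and $N$. We fix Haar measures on $U$
and $N$, and write $e_K$ for the average over a compact group $K$.

The first lemma says that the integral of a matrix coefficient against
$\psi_f$ stabilizes, uniformly in the representation. For regular $f$
such stable integrals are due to Lapid and Mao~\cite{lm}. The groups
$\Gamma_j$ in the proof are a variant of those of Rodier~\cite{r} and
of~\cite{mw}.

\begin{lemma}\label{lemma:stable}
Let $K\subset G$ be a compact open subgroup and let $a\ge0$. There is
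$j_0$ with the following property. Let $j\ge j_0$, let $N'$ be a group
with $N_{j-a}\subset N'\subset N_j$, and let $v$ be a $K$-fixed vector
in any representation $\pi$. Then
\[
e_K\int_{N'}\overline{\psi_f(n)}\,\pi(n)v\,dn
=e_K\int_{N_{j_0}}\overline{\psi_f(n)}\,\pi(n)v\,dn .
\]
\end{lemma}

\begin{proof}
Let $1\ne n\in N$, and let $Z\in\liea{g}_i$ be the lowest nonzero
component of $\log n$. For $X\in\liea{g}_{2-i}$ we have
$\chi(\Ad(n^{-1})X)=-\chi([Z,X])$. This is not identically zero,
because $\ad f$ is injective on $\liea{g}_i$. The set
$N_0\setminus N_{-1}$ is compact. So there is $c\ge0$ such that for each
$n$ in this set some $X\in\varpi^{-c}L_{\le1}$ satisfies
\begin{equation}\label{eq:phase}
\psi\big(\chi(\Ad(n^{-1})X)\big)\ne1 .
\end{equation}
Put
\[
\Lambda_j=\Ad(t^{-j})\,\varpi^{2j-c}L=\bigoplus_i\varpi^{(2-i)j-c}L_i,
\qquad \Gamma_j=\exp\Lambda_j,\qquad
D_j=\exp(\Lambda_j\cap\liea{g}_{\ge2}).
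\]
The map $\varpi^{2j}\Ad(t^{-j})$ preserves $\chi$. Hence for each
$n\in N_j\setminus N_{j-1}$ there is $X\in\Lambda_j\cap\liea{g}_{\le1}$
that satisfies~\eqref{eq:phase}. For large $j$ the following hold.

(i) $\Gamma_j$ is a group normalized by $N_j$, and $\psi_f$ is a
character of $\Gamma_j$. Indeed, $\chi$ maps the error term
of~\eqref{eq:ch} into $\varpi^{2j-2c}\chi(L)$.

(ii) The closed subgroup $\Gamma_j^-$ generated by
$\exp(\Lambda_j\cap\liea{g}_{\le1})$ lies in $K$, since
$\Lambda_j\cap\liea{g}_{\le1}\subset\varpi^{j-c}L$. The character
$\psi_f$ is trivial on $\Gamma_j^-$, and $\Gamma_j=D_j\Gamma_j^-$.

(iii) $D_j\subset N_{j-a-1}$.

Let $w$ be the average of $\overline{\psi_f(d)}\pi(d)v$ over $d\in D_j$.
By (ii) it is also the corresponding average over $\Gamma_j$. So
$\Gamma_j$ acts on $w$ by $\psi_f$. For $n\in N_j\setminus N_{j-1}$ and
$X$ as above, the element $\exp X$ of $K$ acts on $\pi(n)w$ by the
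scalar in~\eqref{eq:phase}. Therefore $e_K\pi(n)w=0$. It follows that
the integral of $\overline{\psi_f(n)}e_K\pi(n)v$ vanishes over every
subset of $N_j\setminus N_{j-1}$ that is stable under right
multiplication by $D_j$.

By (iii) this applies to $N_i\setminus N_{i-1}$ for all large $i$. It
also applies to $N'\cap(N_i\setminus N_{i-1})$ for $j-a<i\le j$, when
$j$ is large. The lemma follows.
\end{proof}

Let $H$ be a closed subgroup of $G$ that centralizes the triple. It
acts on $\liea{g}_1$ by symplectic maps. Let $\widetilde H$ be a finite
central extension of $H$ that acts on $\omega_f$ through the Weil
representation. Then $\widetilde H$ acts on $\pi_f$.

\begin{prop}\label{prop:unitary}
Let $\pi$ be a representation with an invariant inner product.

(1) For $\xi,\xi'\in\pi\otimes\overline\omega_f$ the integral
\[
\langle\xi,\xi'\rangle_f=\int_{U_j}\langle u\xi,\xi'\rangle\,du
\]
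is independent of $j$ for large $j$. If $\xi=v\otimes\varphi$ and
$\xi'=v'\otimes\varphi'$, the bound on $j$ depends only on $\varphi$,
$\varphi'$ and a compact open subgroup that fixes $v$ and $v'$. It does
not depend on $\pi$.

(2) This form induces a positive definite $\widetilde H$-invariant inner
product on $\pi_f$.

(3) If $\pi$ is a tempered representation of $G$, then $\pi_f$ is a
tempered representation of $\widetilde H$.
\end{prop}

\begin{proof}
(1) The function $u\mapsto\langle\omega_f(u)\varphi,\varphi'\rangle$ is
supported in $CN$ for a compact set $C\subset U$. Let $U'$ be a compact
subgroup of $U$ containing $C$. The integral of $\langle u\xi,\xi'\rangle$
over $U'$ equals
\[
\int_{CN/N}\overline{\langle\omega_f(u)\varphi,\varphi'\rangle}
\int_{N\cap U'}\overline{\psi_f(n)}\,\langle\pi(n)\pi(u)v,v'\rangle\,dn\,du,
\]
with representatives $u\in C$. If $K$ fixes $v$ and $v'$, the vectors
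$\pi(u)v$ and $v'$ are fixed by a compact open subgroup that depends
only on $K$ and $C$. Now Lemma~\ref{lemma:stable} gives (1). It also
shows that, for fixed $a$ and large $j$, we may replace $U_j$ by any
group between $U_{j-a}$ and $U_{j+a}$.

(2) The form is $U$-invariant in each variable, so it is defined on
$\pi_f$. For large $j$ we have
\[
\langle\xi,\xi\rangle_f=\operatorname{vol}(U_j)\,\|e_{U_j}\xi\|^2 .
\]
The class of $\xi$ in $\pi_f$ is zero if and only if $e_{U_j}\xi=0$ for
large $j$. Hence the form is positive definite on $\pi_f$.

Let $y\in H$. It preserves the nondegenerate form
$\operatorname{tr}_F(X\,(\ad f)^iY)$ on each $\liea{g}_i$, $i\geq 1$, and
hence the Haar measure of $U$. As $\Ad y$ commutes with $\Ad t$, there is
$a$ with $U_{j-a}\subset y^{-1}U_jy\subset U_{j+a}$ for all $j$. So the
form is invariant.

(3) Let $\xi=v\otimes\varphi$ with $v$ fixed by $K$. The function
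$\langle\pi(g)v,v\rangle$ is a locally uniform limit of functions
$c_\nu(g)=\langle gv_\nu,v_\nu\rangle$, where $v_\nu$ lies in a finite
sum of copies of $L^2(G)$. After averaging over $K$ and truncating, we
may assume that $v_\nu$ is $K$-fixed and has compact support. Put
$\xi_\nu=v_\nu\otimes\varphi$. For $y\in\widetilde H$ we have
\[
\langle y\xi_\nu,\xi_\nu\rangle_f=
\int_{U_j}c_\nu(uy)\,\overline{\langle\omega_f(uy)\varphi,\varphi\rangle}\,du,
\]
and by (1) we can choose $j$ independently of $\nu$. So these functions
of $y$ converge to $\langle y\xi,\xi\rangle_f$. They are all bi-invariant
under one open subgroup, so the convergence is locally uniform. By (2)
they are of positive type. They have compact support, because $c_\nu$
has and the multiplication map $U\times H\to G$ is proper.
\end{proof}

The next result shows that a Whittaker quotient is accounted for by
irreducible quotients. The use of positivity and direct integrals for
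periods of tempered representations goes back to Sakellaridis and
Venkatesh \cite[\S6]{sv}.

\begin{prop}\label{prop:spectral}
For every representation $\Sigma$ of $G$ we have
\begin{equation}\label{eq:spectral}
\dim\Sigma_f\ \ge\ \sum_\sigma\dim\Hom_G(\Sigma,\sigma)\cdot\dim\sigma_f ,
\end{equation}
where $\sigma$ runs over the irreducible representations. Suppose that
$\Sigma$ has countable dimension and an invariant inner product. Then
equality holds, and it still holds if the sum is restricted to the
unitary $\sigma$ that are weakly contained in the completion of $\Sigma$.
\end{prop}

\begin{proof}
Choose finite-dimensional subspaces
$A_\sigma\subset\Hom_G(\Sigma,\sigma)$ for finitely many $\sigma$. By
Schur's lemma the map $\Sigma\to\bigoplus\sigma\otimes A_\sigma^*$ is
surjective. Taking coinvariants gives~\eqref{eq:spectral}.

Now write the completion of $\Sigma$ as a direct integral
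$\int^\oplus\hat\sigma_z\,d\mu(z)$ of irreducible unitary
representations weakly contained in it. Let $\sigma_z$ be the space of
smooth vectors of $\hat\sigma_z$. Choose sections that represent the
vectors of a basis of $\Sigma$. This defines linear maps
$T_z\colon\Sigma\to\hat\sigma_z$. Let $G^\circ$ be a countable dense
subgroup of $G$. Since the basis is countable, $T_z$ commutes with
$G^\circ$ for almost all $z$. For such $z$, a vector fixed by a compact
open subgroup $K$ is mapped to a vector fixed by $G^\circ\cap K$, hence
by $K$. So $T_z\in\Hom_G(\Sigma,\sigma_z)$.

Let $\xi\in\Sigma\otimes\overline\omega_f$ have a nonzero class in
$\Sigma_f$. By Proposition~\ref{prop:unitary}(1), a single $j$ computes
the forms for $\xi$ and for all the vectors $T_z\xi$. Each form is then
the same finite linear combination of matrix coefficients. Hence
\[
0<\langle\xi,\xi\rangle_f=\int\langle T_z\xi,T_z\xi\rangle_f\,d\mu(z).
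\]
So for some $z$ the class of $T_z\xi$ in $(\sigma_z)_f$ is nonzero. Thus
the maps $\Sigma_f\to\sigma_f$ induced by homomorphisms
$\Sigma\to\sigma$, with $\sigma$ weakly contained in the completion,
have no common kernel. If the restricted sum is finite, it is therefore
an upper bound for $\dim\Sigma_f$. If it is infinite, there is nothing
to prove.
\end{proof}

It remains to show that the longest block can be removed first. This is
an exchange of roots in the sense of~\cite{grs}. The corresponding
statement about non-vanishing is used in~\cite{jllmz}. We give a proof
by the deformation method of~\cite{ggs1}.

\begin{lemma}\label{lemma:remove}
In Recipe~\ref{recipe:blocks} put $f'=f-f_1$, an element of the Lie
algebra $\liea{g}'$ of $G_1$. For every representation $\pi$ of $G$ we
have $\pi_f\cong(\pi_{f_1})_{f'}$.
\end{lemma}

\begin{proof}
Put $n=n_1$, and write $h=h_1+h'$ and $\chi=\chi_1+\chi'$ according to
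$f=f_1+f'$. We have $\liea{g}=\liea{g}''\oplus\liea{g}'\oplus\liea{w}$,
where $\liea{g}''$ is the Lie algebra of $V_1$ and
$\liea{w}\cong\Hom(V_1,V^{(1)})$. Let $\liea{w}(a,b)$ be the part of
$\liea{w}$ on which $\ad h_1=a$ and $\ad h'=b$. If it is nonzero, then
$|a|\le n-1$ and $a\equiv n-1\bmod2$. Since $V_1$ is a longest block, we
also have $|b|\le n-1$.

The bidegrees in $\liea{g}''$ have the form $(a,0)$ with $a$ even, and
those in $\liea{g}'$ have the form $(0,b)$. We have
$[\liea{w},\liea{w}]\subset\liea{g}''\oplus\liea{g}'$. The functionals
$\chi_1$ and $\chi'$ vanish on $\liea{w}$, and they are supported in the
bidegrees $(2,0)$ and $(0,2)$.

For $0\le s\le1$ let $W_s$ be the sum of the $\liea{w}(a,b)$ with
$a+sb=1$. We claim that $\chi_1([X,Y])$ is nondegenerate on $W_s$. If
$0\neq\liea{w}(a,b)\subset W_s$, then $a\ge2-n$, and so $a\ge3-n$ by
parity. Hence $\ad f_1$ maps $\liea{w}(a,b)$ bijectively onto
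$\liea{w}(a-2,b)$. This means that $\chi_1([X,Y])$ pairs $\liea{w}(a,b)$
perfectly with $\liea{w}(2-a,-b)\subset W_s$, which proves the claim.
Fix a Lagrangian subspace $\liea{l}_0$ of $\liea{w}(1,0)$. Then
\[
\liea{l}_s^\pm=\liea{l}_0\oplus
\bigoplus_{a+sb=1,\ \pm b>0}\liea{w}(a,b)
\]
are Lagrangian subspaces of $W_s$ for this form.

Let $\liea{m}'$ be the sum of $\liea{g}'_{\ge2}$ and a Lagrangian
subspace of $\liea{g}'_1$. Put
\[
\liea{z}_s=\liea{g}''_{\ge2}\oplus\liea{m}'\oplus
\bigoplus_{a+sb>1}\liea{w}(a,b),\qquad
\liea{r}_s=\liea{z}_s\oplus W_s,\qquad
\liea{m}_s^\pm=\liea{z}_s\oplus\liea{l}_s^\pm .
\]
Let $0<s<1$. The bracket of two elements of $\liea{r}_s\cap\liea{w}$ has
bidegrees with $a+sb\ge2$. So it lies in
$\liea{g}''_{\ge2}\oplus\liea{g}'_{>2}$. It is annihilated by $\chi'$,
and also by $\chi_1$ if one of the two elements lies in $\liea{z}_s$.
The bracket of $\liea{g}''_{\ge2}\oplus\liea{m}'$ with
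$\liea{r}_s\cap\liea{w}$ lies in $\liea{z}_s\cap\liea{w}$. Therefore
Lemma~\ref{lemma:svn} applies to $\liea{r}_s$ and $\liea{z}_s$, and
\[
\pi_{M_s^-,f}\cong\pi_{M_s^+,f}\qquad(0<s<1).
\]
There are only finitely many $s\in(0,1)$ with $W_s\ne\liea{w}(1,0)$. If
none of them lies strictly between $s$ and $s'>s$, then
$\liea{m}_s^+=\liea{m}_{s'}^-$. We conclude that
$\pi_{M_0^+,f}\cong\pi_{M_1^-,f}$.

Consider $s=1$. The space $\liea{l}_1^-$ has $b\le0$, so it is isotropic
for $\chi'([X,Y])$ as well. It has half the dimension of $W_1$, and
$\liea{g}_1=\liea{g}'_1\oplus W_1$. So $\liea{m}_1^-$ is the sum of
$\liea{g}_{\ge2}$ and a Lagrangian subspace of $\liea{g}_1$. Hence
$\pi_{M_1^-,f}\cong\pi_f$.

Consider $s=0$. Here $W_0$ is the degree one space for $h_1$. Let
$\liea{q}$ be the sum of $\liea{l}_0^+$ and the part of $\liea{g}$ of
$h_1$-degree at least two. Then $M_0^+=M'\ltimes Q$, and
$\pi_{Q,f_1}\cong\pi_{f_1}$ by Lemma~\ref{lemma:svn}. The group $M'$ and
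an element $t'$ over $\varpi^{h'}$ preserve $\liea{l}_0^+$. So the group
they generate acts on the $(Q,\psi_{f_1})$-equivariant functional of
$\omega_{f_1}$ by a smooth character. This character is trivial on $M'$,
because conjugation by $t'$ contracts $M'$. Thus the isomorphism
commutes with $M'$, and
$\pi_{M_0^+,f}\cong(\pi_{f_1})_{M',f'}\cong(\pi_{f_1})_{f'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We use induction on $r$. The case $r=0$ is trivial. Put
$\Sigma=\pi_{f_1}$, a representation of $G_1$ of countable dimension. By
Lemma~\ref{lemma:remove} and Proposition~\ref{prop:spectral},
\[
\dim\pi_f=\dim\Sigma_{f'}\ \ge\ \sum_\sigma m_1(\pi,\sigma)\dim\sigma_{f'} .
\]
With the induction hypothesis this gives (1).

If $\pi$ is unitary, then $\Sigma$ has an invariant inner product by
Proposition~\ref{prop:unitary}(2). By Proposition~\ref{prop:spectral},
$\dim\pi_f$ then equals the sum over the unitary $\sigma$. If $\pi$ is
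tempered, so is $\Sigma$ by Proposition~\ref{prop:unitary}(3), and
$\dim\pi_f$ equals the sum over the tempered $\sigma$. Each
$m_1(\pi,\sigma)$ is $0$ or $1$ by Theorem~\ref{thm:one}. Applying the
induction hypothesis to $(\sigma,f')$ gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
First let $\pi$ be tempered, and let $f$ lie in a leading orbit. Then
$f$ is good. This is due to M{\oe}glin~\cite{m96}, and it can be seen as
follows. If $f$ is not good, one of the multiplicity spaces of the
$\liea{sl}_2$-module $V$ is a nonzero symplectic space. So the
centralizer of the triple contains $\lieg{SL}_2(F)$. By
Theorem~\ref{thm:mw} and Proposition~\ref{prop:unitary}, $\pi_f$ is a
nonzero finite-dimensional tempered representation of a finite cover of
$\lieg{SL}_2(F)$. This is impossible, since that group is not amenable.

There are finitely many nilpotent orbits, so every orbit with
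$\pi_f\ne0$ lies below a leading one. Hence the leading orbits are the
maximal good orbits with $\pi_f\ne0$. The assertions now follow from
Theorems~\ref{thm:mw} and~\ref{thm:count}(3).

Next let $\pi$ have a generic parameter, and write it as in
Theorem~\ref{thm:ggp}(1). Let $\pi'$ be obtained by replacing the $s_j$
by imaginary numbers in general position. Then $\pi'$ is irreducible and
tempered. The restrictions of $\pi$ and $\pi'$ to a special maximal
compact subgroup are isomorphic. So their characters have the same
expansion at the identity.

The parameters of $\pi$ and $\pi'$ both have the component group of
$\pi^0$, with the same character. They differ by unramified twists of
summands $\kappa\oplus\kappa^*$, where $\kappa^*$ is the dual or the
conjugate dual of $\kappa$. The root number of such a sum is
$\det\kappa(-1)$, or $1$ in the conjugate dual case
\cite[\S5]{ggp}. It is not changed by an unramified twist of $\kappa$.
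The same holds after tensoring with a summand of the other parameter. So
Theorem~\ref{thm:ggp}(2) gives $m_1(\pi,\sigma)=m_1(\pi',\sigma)$ for
all tempered $\sigma$. Thus $\pi$ and $\pi'$ have the same number of
tempered patterns for every good $f$, and the theorem for $\pi$ follows
from the theorem for $\pi'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jlz}]
By Theorem~\ref{thm:count}(1), the orbits of
$\operatorname{WF}_{\mathrm{ari}}(\pi)$ have $\pi_f\neq0$. By
Theorem~\ref{thm:mw}, each of them therefore lies below a leading orbit.
By Theorem~\ref{thm:cycle}, every leading orbit belongs to
$\operatorname{WF}_{\mathrm{ari}}(\pi)$.
\end{proof}

\section{More on the orthogonal groups}\label{section:orthogonal}

Let $G=\lieg{SO}(V)$, and let $(\sigma_i)$ be a tempered pattern for a
tempered representation $\pi$. The parameter $\phi_i$ of $\sigma_i$ is a
representation of $W_F\times\lieg{SL}_2(\CC)$ of dimension
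$2\lfloor\frac12\dim V^{(i)}\rfloor$. It is symplectic if $\dim V^{(i)}$
is odd and orthogonal otherwise, so the types alternate. An element of
the component group is represented by an even-dimensional summand
$\alpha\subset\phi_i$ of the same type as $\phi_i$. In the present case
Theorem~\ref{thm:ggp}(2) says that, for $\beta=\phi_{i-1}$ and for
$\beta=\phi_{i+1}$,
\begin{equation}\label{eq:gp}
\eta_i(\alpha)=\varepsilon(\tfrac12,\alpha\otimes\beta,\psi)\,
\det\alpha(-1)^{\dim\beta/2}\,\det\beta(-1)^{\dim\alpha/2}.
\end{equation}
If $\phi_i$ is orthogonal, $\eta_i$ is normalized here by a Whittaker
datum that depends on the step. A change of the datum multiplies
$\eta_i(\alpha)$ by a value of $\det\alpha$, see~\cite{ag}.

These equations take the place of the interlacing inequalities of
Gelfand and Tsetlin. Some of them are very simple. Let $S_a$ be the
irreducible $a$-dimensional representation of $\lieg{SL}_2(\CC)$, with
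$S_0=0$. The next lemma is a standard computation of root numbers.

\begin{lemma}\label{lemma:interlace}
Let $\rho$ be an irreducible self-dual representation of $W_F$ and let
$a\ge1$. Suppose that $\alpha=\rho\otimes(S_{a+1}\oplus S_{a-1})$ is a
summand of $\phi_i$ of the same type as $\phi_i$. Then $\eta_i(\alpha)$
does not depend on the Whittaker datum. It equals $(-1)^k$, where $k$ is
the multiplicity of $\rho\otimes S_a$ in either of the neighbours
$\phi_{i-1}$ and $\phi_{i+1}$.
\end{lemma}

\begin{proof}
We have $\alpha=\theta\otimes S_2$ with $\theta=\rho\otimes S_a$. So
$\det\alpha=1$, which gives the first assertion. Write
$\theta\otimes\beta=\bigoplus_c\tau_c\otimes S_c$ with self-dual
representations $\tau_c$ of $W_F$. The multiplicity of the trivial
representation in $\tau_1$ is $k$.

For self-dual $\tau$ let $\delta(\tau)$ be the determinant of
$-\mathrm{Frob}$ on the inertia invariants of $\tau$. It equals $-1$
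raised to the multiplicity of the trivial representation in $\tau$. For
$c\ge1$ we have
\[
\varepsilon(\tau\otimes S_c)=\varepsilon(\tau)^c\,\delta(\tau)^{c-1},
\qquad \varepsilon(\tau)^2=\det\tau(-1).
\]
Since $S_c\otimes S_2=S_{c+1}\oplus S_{c-1}$, the factors
$\delta(\tau_c)$ with $c\ge2$ occur with even exponent in
$\varepsilon(\alpha\otimes\beta)$. Hence
$\varepsilon(\alpha\otimes\beta)=\det(\theta\otimes\beta)(-1)\,(-1)^k$.
As $\dim\beta$ is even, the first factor is
$\det\beta(-1)^{\dim\theta}$. It cancels against the last factor
of~\eqref{eq:gp}.
\end{proof}

We call $(\phi,\eta)$ \emph{cuspidal} if two conditions hold. First,
\[
\phi=\bigoplus_\rho\rho\otimes(S_{a_\rho}\oplus S_{a_\rho-2}\oplus\cdots),
\]
with distinct self-dual $\rho$ and all summands of the type of $\phi$.
Second, $\eta(\rho\otimes(S_{a+1}\oplus S_{a-1}))=-1$ whenever $a\ge1$
and $\rho\otimes S_{a+1}\subset\phi$. By work of M{\oe}glin~\cite{m14},
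these are the enhanced parameters of the supercuspidal representations
(we leave aside the split torus $\lieg{SO}(1,1)$).

\begin{cor}\label{cor:bound}
Let $\pi$ be a representation of $\lieg{SO}(V)$ with a cuspidal
parameter $(\phi,\eta)$. Let $(b_k)$ be the partition given by the
restriction of $\phi$ to $\lieg{SL}_2(\CC)$, and let $(c_j)$ be its dual
partition. Then the Jordan type $(n_j)$ of every leading orbit of $\pi$
satisfies
\[
n_1+\dots+n_j\le c_1+\dots+c_j+\dim V-\dim\phi\qquad\text{for all }j\geq1.
\]
Equivalently, it is at most the Barbasch--Vogan dual of $(b_k)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:cycle} the orbit has a tempered pattern. We claim
that $\rho\otimes S_a$ has odd multiplicity in $\phi_j$ whenever
$1\le a\le a_\rho-j$ and $a\equiv a_\rho-j\bmod 2$. For $j=0$ this is
the first condition on $\phi$. For $j=1$ it follows from the second
condition and Lemma~\ref{lemma:interlace}.

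Suppose that the claim holds for $j-1$ and $j$. Let $a\le a_\rho-j-1$
have the parity of $a_\rho-j-1$. Then $\phi_j$ contains
$\rho\otimes(S_{a+1}\oplus S_{a-1})$. By Lemma~\ref{lemma:interlace} the
multiplicities of $\rho\otimes S_a$ in $\phi_{j+1}$ and $\phi_{j-1}$
have the same parity, and the latter is odd. This proves the claim.

It follows that for $j\le r$
\[
\dim V-(n_1+\dots+n_j)\ge\dim\phi_j\ge\sum_k\max(b_k-j,0)
=\dim\phi-(c_1+\dots+c_j).
\]
This is the stated inequality, and the case $j>r$ follows from $j=r$.
The Barbasch--Vogan dual of $(b_k)$ is the largest orthogonal partition
that satisfies these inequalities.
\end{proof}

This is the supercuspidal case, for all special orthogonal groups and
all $p$, of the upper bound conjectured in \cite{ck} and~\cite{hlls}.
For approaches through endoscopic transfer see \cite{ac,ls}.

\begin{re}
As an illustration let $V$ be split of dimension five. Let
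$\phi=(\mu_1\oplus\mu_2)\otimes S_2$ with distinct characters
$\mu_1,\mu_2$ of order at most two, and let $\eta$ be $-1$ on both
summands. By Corollary~\ref{cor:bound} the leading orbits have Jordan
type at most $(3,1,1)$. For this type, Lemma~\ref{lemma:interlace} shows
that the equations for $\eta$ hold exactly if
$\phi_1=\mu_1\oplus\mu_2$. This fixes the discriminant of $V^{(1)}$, and
just one orbit of type $(3,1,1)$ has this discriminant. So $\pi$ has a
single leading orbit, and its coefficient is $1$.
\end{re}

\end{document}
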